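\documentclass[12pt,leqno]{amsart}
\usepackage{times,fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}[thmintro]
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\delbar}{{\bar\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
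\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\Bl}{\operatorname{Bl}}

\title[Stable integrability in dimension six]{Almost complex six-manifolds are complex\\ after blow-ups and conifold transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve a stable form of Yau's integrability problem in real dimension six, with no restriction on the fundamental group. Every closed almost complex $6$-manifold $M$ can be turned into a compact complex threefold by finitely many smooth blow-ups, followed by finitely many surgeries on $2$-spheres which are contractible in $M$. Conversely, only almost complex manifolds have this property. The complex structures are obtained from surface bundles over $4$-manifolds, whose Nijenhuis tensor we cancel by gluing in quotients of $\SL$ along many curves.
\end{abstract}
\maketitle

\section{Introduction}

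An almost complex structure $J$ comes from a holomorphic atlas exactly when its Nijenhuis tensor $N_J$ vanishes. Coelho, Placini and Stelzig \cite{CPS} proved an $h$-principle for lower bounds on the rank of $N_J$, so homotopy theory decides whether $N_J$ can be made large. Whether it can be made zero on a closed manifold is much less understood. In real dimension $4$ there are further obstructions \cite{VdV}. In higher dimensions none is known, and Yau \cite[Problem~52]{Yau} asked whether every closed almost complex manifold of dimension at least $6$ is complex; see \cite{Ste} for a survey.

In dimension $6$, complex structures have recently been constructed on particular manifolds, notably on $S^6$ \cite{Alp,Eng,LR} and on $S^2\times S^4$ \cite{GFL}. The main general existence result is that of Taubes \cite{Tau}: every closed oriented $4$-manifold carries an anti-self-dual metric after enough blow-ups, and its twistor space is then a complex threefold. This realizes every finitely presented group $\pi$ as a fundamental group. However, twistor spaces are sphere bundles over $4$-manifolds, and their fundamental class vanishes in $H_6(\pi)$. In this paper we prove a statement in the spirit of Taubes' theorem which applies to every closed almost complex $6$-manifold.

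\subsection{Existence}
We use the smooth versions of two standard operations on threefolds. A \emph{blow-up} of an oriented $6$-manifold is performed at a point, or along a closed embedded surface with a chosen complex structure on its normal bundle. A \emph{conifold transition} replaces an embedded $S^2\times D^4$ by $D^3\times S^3$. This is what happens when a rational curve is contracted to a node which is then smoothed \cite{Fri,Rei}.

A \emph{stabilization} of $M$ is a manifold obtained from $M$ by finitely many blow-ups, followed by conifold transitions along finitely many disjoint spheres which are null-homotopic after blowing down to $M$. The last condition ensures that nothing in $M$ is killed: a stabilization maps to $M$ with degree one and has the same fundamental group.

\begin{thmintro}\label{thm:A}
For a closed connected oriented $6$-manifold $M$, the following are equivalent:
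\begin{enumerate}[(a)]
\item $M$ admits an almost complex structure.
\item Some stabilization $X$ of $M$ admits a complex structure.
\item There is a map of degree one from a compact complex threefold to $M$.
\end{enumerate}
Moreover, the complex structure in (b) can be chosen with $H^2(X,T_X)=0$.
\end{thmintro}

Thus an obstruction to integrability in dimension $6$, if there is one, cannot survive stabilization. In particular, it cannot be read off from the fundamental group and the fundamental class:

\begin{corintro}\label{cor:A1}
Every closed connected almost complex $6$-manifold receives a map of degree one from a compact complex threefold which is an isomorphism on fundamental groups.
\end{corintro}

This applies, for instance, to a closed real hyperbolic spin $6$-manifold. By contrast, a map from a compact K\"ahler manifold to a real hyperbolic manifold vanishes on homology above degree two \cite{CT}. In dimension $4$ the analogue of the corollary fails, since the fundamental groups of complex surfaces are restricted. In the symplectic category, maps of positive degree to arbitrary closed oriented manifolds of even dimension were constructed by Fine and Panov \cite{FP2}.

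Theorem~\ref{thm:A} does not settle Yau's problem itself. We have no bound on the number of operations, and we do not know whether either type can be dispensed with.

\subsection{Surface bundles}
The analytic part of the proof is an existence theorem for surface bundles. Let $C$ be a closed oriented surface with trivial normal bundle in a $6$-manifold, and $\cH$ a handlebody with $\partial\cH=C$. A \emph{handlebody surgery} replaces $C\times D^4$ by $\cH\times S^3$. If a map $f$ is defined on the $6$-manifold and $f|_C$ extends over $\cH$, then $f$ extends over the trace of the surgery, and we say that the surgery is \emph{compatible} with $f$.

\begin{thmintro}\label{thm:B}
Let $X_0\to B$ be a bundle of closed connected oriented surfaces $C$ of genus $g\geq 2$ over a closed connected parallelizable $4$-manifold, containing a trivial disc bundle $B\times D^2$. Let $f\colon X_0\to M$ be a map to a connected finite complex such that $f|_C$ is $\pi_1$-surjective and extends over a handlebody. Then finitely many blow-ups of points and of lines in their exceptional planes, and finitely many compatible handlebody surgeries, turn $X_0$ into a compact complex threefold $X$ such that:
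\begin{enumerate}[(1)]
\item $H^2(X,T_X)=0$, and $X\to M$ is an isomorphism on $\pi_1$.
\item $X$ contains a smooth curve of genus $g$ on which $X\to M$ is homotopic to $f|_C$, and whose normal bundle is globally generated with vanishing $H^1$.
\end{enumerate}
\end{thmintro}

When the base is scaled up, $X_0$ carries almost complex structures with small Nijenhuis tensor. The linearized integrability equation is obstructed, but the obstructions are detected by integration over curves. Gluing in a Schottky quotient $\Gamma\backslash\SL$ along a curve adds a multiple of the corresponding current to the equation, and sufficiently many such terms remove all obstructions.

Cancelling a curvature term by many small gluings is the idea of Taubes \cite{Tau}. A single gluing is of the type studied by Donaldson and Friedman \cite{DF}, and its effect on obstructions is a higher genus version of the one found by Friedman for nodes \cite{Fri}. The compactification of $\Gamma\backslash\SL$ that we use is due to Guillot \cite{Gui}, see also \cite{MO}. The relation between the conifold and hyperbolic $3$-space was exploited by Fine and Panov \cite{FP1}.

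\subsection{Structure of the paper}
Section~\ref{sec:bundles} contains the proof of Theorem~\ref{thm:B}. After some preliminaries we describe the pieces that are glued in (Section~\ref{sec:fillings}), prove a gluing result which is uniform in their number (Section~\ref{sec:gluing}), and apply it twice (Section~\ref{sec:proofB}).

Section~\ref{sec:existence} is topological. Using work of Galatius and Randal-Williams \cite{GRW}, we attach a suitable surface bundle to each almost complex $6$-manifold. Kreck's stable classification \cite{Kre} then identifies a blow-up of the resulting threefold with a stabilization.

\section{Complex structures from surface bundles}\label{sec:bundles}

\subsection{Preliminaries}
Let $(X,J)$ be an almost complex $6$-manifold and $T=T^{1,0}X$. We regard $N_J$ as the $T$-valued $(0,2)$-form $N_J(v,w)=[v,w]^{1,0}$. The operator $\delbar_v\xi=[v,\xi]^{1,0}$ extends to $T$-valued $(0,q)$-forms, and the Jacobi identity gives $\delbar N_J=0$.

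A small $T$-valued $(0,1)$-form $\phi$, called a Beltrami form, defines a structure $J_\phi$ with $(0,1)$-vectors $v+\phi v$. We identify its bundles with those of $J$ by $v\mapsto v+\phi v$ and $T\cong T_\C X/T^{0,1}_\phi$, and write $N(\phi)$ and $\delbar_\phi$ for its Nijenhuis tensor and its operator. Then
\begin{equation}\label{eq:MC}
N(\phi)=N_J+\delbar\phi+(\text{quadratic and cubic terms in }\phi,\nabla\phi),\qquad \delbar_\phi N(\phi)=0 .
\end{equation}
The coefficients of $\delbar_\phi-\delbar$ are bounded by $\phi$ and $\nabla\phi$. Differentiating the second identity at $\phi=0$ shows that those of $\delbar^2$ are bounded by $N_J$ and $\nabla N_J$. If $J$ is integrable, then $N(\phi)=\delbar\phi+\frac12[\phi,\phi]$. If $J_\phi$ is integrable as well, then $\delbar_\phi=\delbar+[\phi,\cdot\,]$.

All metrics will have bounded geometry. We measure $(0,q)$-forms, $q=1,2,3$, in possibly weighted H\"older norms $C^{3-q,1/2}$. Estimates written with $O(\cdot)$ include derivatives, and $c$ denotes a constant which may change from line to line.

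\begin{defin}
A sequence $\cE^1\xrightarrow{d}\cE^2\xrightarrow{d}\cE^3$ of bounded operators between Banach spaces is \emph{$(c,\eps)$-exact} if for every $y\in\cE^2$ there is $x\in\cE^1$ with
\[
\|x\|\leq c\|y\|,\qquad \|y-dx\|\leq\eps\|y\|+c\|dy\|.
\]
\end{defin}

\begin{lem}\label{lem:iterate}
A $(c,\frac12)$-exact sequence is $(4c,16c^2\|d\circ d\|)$-exact.
\end{lem}
\begin{proof}
Start with $y_0=y$. As long as $\|y_n\|>4c\|dy_n\|$, the definition gives $y_{n+1}=y_n-dx_n$ with $\|y_{n+1}\|\leq\frac34\|y_n\|$. The sum $x$ of the $x_n$ has norm at most $4c\|y\|$. Either $y=dx$, or the process stops and $\|y-dx\|\leq4c\|dy-ddx\|$.
\end{proof}

In particular, if each member of a compact continuous family of complexes is $(c,0)$-exact for some $c$, then one $c$ serves for the whole family.

Let $E$ be a smooth divisor in a compact complex threefold $W$, with defining section $u$, and put $\Theta=T_W(-\log E)$. A Hermitian metric on $\Theta$ is a metric on $W\setminus E$ with cylindrical ends. We use it to define norms.

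\begin{lem}\label{lem:weighted}
Let $\delta\in\R\setminus\Z$. If $H^2(W,\Theta(-\lceil\delta\rceil E))=0$, then the $\delbar$-complex of $T$-valued forms on $W\setminus E$ of class $|u|^\delta C^{3-q,1/2}$ is $(c,0)$-exact for some $c$. This applies if $-2<\delta<-1$ and $E$ is the exceptional divisor of the blow-up of a threefold $X$ with $H^2(X,T_X)=0$ along disjoint smooth curves.
\end{lem}
\begin{proof}
The smooth forms on $W\setminus E$ which are locally $O(|u|^\delta)$ form a complex of fine sheaves on $W$, with kernel $\Theta(-\lceil\delta\rceil E)$ in degree zero. Near a point of $E$ it is the Koszul complex of $\bar u\partial_{\bar u},\partial_{\bar z_1},\partial_{\bar z_2}$. The usual inductive proof of the Dolbeault lemma applies once we can invert $\bar u\partial_{\bar u}$ in this class. After multiplying by a power of $u$ we may assume $-1<\delta<0$. A solution of $\bar u\partial_{\bar u}h=k$ is then
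\[
h(u)=\frac1\pi\int_\C\frac{k(ut)}{\bar t(1-t)}\,dA(t),
\]
because $|t|^{\delta-1}|1-t|^{-1}$ is integrable. Hence the global sections compute $H^*(W,\Theta(-\lceil\delta\rceil E))$.

On a manifold of bounded geometry, a uniform parametrix of the Laplacian \cite{Shu} gives
\begin{equation}\label{eq:parametrix}
1=\delbar P+P\delbar+S,
\end{equation}
where $P$ gains one derivative, $S$ is smoothing, and both enlarge supports by an arbitrarily small amount. So the H\"older complex is exact in degree $2$ and has finite-dimensional cokernel in degree $3$. The first claim follows from the open mapping theorem.

For a blow-up $b\colon W\to X$ along $C$, local coordinates show that $b^*T_X\subset\Theta(E)$ with quotient $b^*T_C\otimes\cO_E(E)$. The quotient has no cohomology, so $H^2(W,\Theta(E))=H^2(X,T_X)$.
\end{proof}

\subsection{Handlebody fillings}\label{sec:fillings}
Let $C$ be a Riemann surface of genus $g\geq2$ bounding a handlebody $\cH$. By Koebe's retrosection theorem there is a Schottky group $\Gamma$, with domain of discontinuity $\Omega\subset\PP^1$, such that $\cH=\Gamma\backslash(\HH^3\cup\Omega)$ and $C=\Gamma\backslash\Omega$. It depends smoothly on the conformal structure. We lift the free group $\Gamma$ to $\SL$. Then $\cO(-1)$ descends to a line bundle $\kappa$ on $C$ with $\kappa^2=K_C$.

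\begin{lem}\label{lem:Bers}
For $m\geq0$, the natural map $H^1(\Gamma,H^0(\PP^1,\cO(m)))\to H^1(C,\kappa^{-m})$ is an isomorphism.
\end{lem}
For even $m$ this is classical \cite{Ber}, but we also need odd $m$.
\begin{proof}
Both sides have dimension $g$ if $m=0$ and $(m+1)(g-1)$ otherwise, so we prove injectivity. For $m=0$, it says that a holomorphic $1$-form with vanishing periods on the meridians is zero.

Let $m\geq1$, and suppose that a cocycle equals $\gamma h-h$ for a holomorphic section $h$ of $\cO(m)$ over $\Omega$. Let $\tilde h(z)\in H^0(\PP^1,\cO(m))$ be the $m$-th Taylor polynomial of $h$ at $z$, in a variable $t$. Then $\gamma\tilde h-\tilde h$ is the same cocycle, and $d\tilde h=h^{(m+1)}(z)(t-z)^m dz/m!$. Extend $\tilde h$ smoothly to $\HH^3\cup\Omega$, keeping this transformation law, so that it is constant along the lines of a collar of $\partial\cH$. Then $d\tilde h$ is a closed $1$-form on $\Gamma\backslash\HH^3$, with values in a flat bundle, which represents the cocycle. At height $y$ in the upper half space its norm for the canonical metric on this bundle is $O(y^{1+m/2})$, so it is square integrable. By Raghunathan's theorem (see \cite[\S2]{MP}), a closed $L^2$ $1$-form on a complete hyperbolic $3$-manifold, with values in a non-trivial irreducible holomorphic representation of $\SL$, is exact.
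\end{proof}

Compactify $\SL$ to the quadric
\[
Q=\{[A:u]\in\PP(\C^{2\times2}\oplus\C)\mid\det A=u^2\},
\]
on which $\Gamma$ acts by left multiplication. The map $[A:u]\mapsto[AA^*]$ from $Q$ to $\HH^3\cup\PP^1$ is equivariant. Hence $\Gamma$ acts freely, properly and cocompactly on the preimage $Q_\Omega$ of $\HH^3\cup\Omega$. The quotient $Q_\Gamma$ is the union of $\Gamma\backslash\SL$ and the divisor $E=\{u=0\}=C\times\PP^1$, whose normal bundle is $\kappa^{-1}\boxtimes\cO(1)$.

\begin{defin}
A \emph{filling datum} consists of $C$ and $\Gamma$ as above, a line bundle $L$ on $C$ of degree at least $3g$, and a section $q$ of $L\otimes\kappa^{-1}$ with reduced zero divisor $D$. Let $V$ be the blow-up of $Q_\Gamma$ along $D\times\PP^1\subset E$, and denote the proper transform of $E$ again by $E$. The \emph{filling} is $Z=V\setminus E$.
\end{defin}

The normal bundle of $E$ in $V$ is $L^{-1}\boxtimes\cO(1)$. We write $\Theta$ for the logarithmic tangent bundle of $Q$ and of $Q_\Gamma$, and $\Theta_V$ for that of $V$.

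\begin{prop}\label{prop:vanishing}
$H^2(V,\Theta_V(-2E))=0$.
\end{prop}
\begin{proof}
\emph{Step 1: $H^2(Q_\Gamma,\Theta)\to H^2(Q_\Gamma,\Theta(kE))$ is injective for $k\geq0$.} On $Q$ there is an exact sequence $0\to\Theta\to\cO(1)^4\to\cO(2)\to0$, in which the last map is the differential of $\det$. It gives $H^1(Q,\Theta(k))=H^2(Q,\Theta(k))=0$ for $k\geq0$. So for $k\geq1$ all sections of $\Theta(k)$ over $\PP^1\times\PP^1=\{u=0\}$ extend to $Q$. On this divisor, $\Theta(k)$ has an equivariant filtration with quotients $\cO(k,k)$, $\cO(k+2,k)$ and $\cO(k,k+2)$. The functor $H^1(\Gamma,\cdot)$ is right exact because $\Gamma$ is free. Hence Lemma~\ref{lem:Bers} shows that the composition
\[
H^1(\Gamma,H^0(Q,\Theta(k)))\lra H^1(Q_\Gamma,\Theta(kE))\lra H^1(E,\Theta(kE)|_E)
\]
is onto for $k\geq1$, which proves the claim. All vector fields on $\PP^1\times\PP^1$ extend to $Q$, so the same argument shows that
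\begin{equation}\label{eq:onto}
H^1(Q_\Gamma,\Theta)\lra H^1(E,T_E)\quad\text{is onto.}
\end{equation}

\emph{Step 2: $H^2(Q_\Gamma,\Theta)=0$.} For $[A:u]$ in a compact subset of $Q_\Omega$ and $\gamma\in\Gamma$ we have $\|\gamma\|\|A\|\leq c\|\gamma A\|$. Indeed, every accumulation point of the matrices $\gamma/\|\gamma\|$ has rank one and kernel in the limit set, while $A$ is invertible or has image in $\Omega$. So $|u|\leq c\|\gamma\|^{-1}$ on the $\gamma$-translate of a fundamental domain. Let $y$ be a smooth, closed, invariant $\Theta$-valued $(0,2)$-form on $Q_\Omega$. On this translate each derivative of $y$ is bounded by a power of $\|\gamma\|$. Hence for large $k$ the form $u^ky$ extends by zero to a closed $C^3$ form on $Q$ with values in $\Theta(k)$.

Write $u^ky=\delbar x$ on $Q$. For free generators $\gamma$ of $\Gamma$ write $\gamma x-x=\delbar v_\gamma$, and extend $v_\gamma$ to a cocycle. On $Q_\Omega$ the action is proper, so a partition of unity gives $v$ with $v_\gamma=\gamma v-v$. Then $x-\delbar v$ is invariant. So $y$ is exact in $\Theta(kE)$ on $Q_\Gamma$, and by Step~1 it is exact in $\Theta$.

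\emph{Step 3: the blow-up.} The sheaf $\Theta_V$ has no higher direct images on $Q_\Gamma$, and its direct image is the kernel of the surjection from $\Theta$ to the normal bundle of $D\times\PP^1$ in $E$. This normal bundle is trivial. Hence $H^2(V,\Theta_V)=0$, and by \eqref{eq:onto} the map $H^1(V,\Theta_V)\to H^1(E,T_E)$ is onto.

Now consider $0\to\cO_E\to\Theta_V|_E\to T_E\to0$. Let $z$ be a coordinate on $C$ centred at a point of $D$. In the coordinates $z$ and $\tilde u=u/z$ on $V$, the field $\partial_z$ becomes $\partial_z-z^{-1}\tilde u\partial_{\tilde u}$. So the classes in $H^1(V,\Theta_V)$ which move the points of $D$ restrict to the image of the coboundary $H^0(\cO_D(D))\to H^1(C,\cO)=H^1(E,\cO)$. This coboundary is onto since $\deg D>2g-2$. Therefore $H^1(V,\Theta_V)\to H^1(E,\Theta_V|_E)$ is onto, and $H^2(V,\Theta_V(-E))=0$. Finally, $H^1(E,\Theta_V(-E)|_E)=H^1(C,L)^2=0$.
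\end{proof}

Let $Y$ be the total space of $\nu=L\oplus L$ and let $r$ be a Hermitian norm on it. We give $Y\setminus C$ a $\C^*$-invariant metric. Note that $q^2$ is a section of $T_C\otimes L^2=K_Y^{-1}|_C$.

\begin{lem}\label{lem:end}
The end of $Z$ can be identified with $\{r>r_0\}\subset Y$ so that the following holds.
\begin{enumerate}[(a)]
\item The complex structure $J_Z$ has Beltrami form $\psi=\mu+O(r^{-4})$, where $\mu$ is a $\delbar$-closed form on $Y\setminus C$ with $t^*\mu=t^{-2}\mu$ for $t\in\C^*$.
\item There is a $\delbar$-closed $T$-valued $(0,1)$-form $\eta$ on $Z$ with $\eta=\mu+O(r^{-4})$.
\item Let $\chi(r)$ have compact support and equal $1$ near $C$. If $\omega$ is a smooth $\delbar$-closed $(0,1)$-form with values in $\Omega^1_Y\otimes K_Y$, defined near the support of $\chi$, then
\[
\int_Y\delbar\chi\wedge\mu\wedge\omega=\pm4\pi^2\int_Cq^2\,\omega .
\]
\end{enumerate}
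These choices can be made smoothly in smooth families of filling data.
\end{lem}
\begin{proof}
Assume $\Omega\subset\C$, and regard $q$ locally as a function. Write
\[
A=\begin{pmatrix}z_1v_1&z_2v_2\\ v_1&v_2\end{pmatrix}\in\SL,\qquad z_1-z_2=\frac1{v_1v_2}.
\]
For $j=1,2$, where $|v_j|\geq\frac12|v|$, use the chart $z=z_j$, $(w_1,w_2)=q(z_j)(v_1,v_2)$. Then $z$, $1/w_j$ and $w_{3-j}/w_j$ are coordinates on $V$ near $E$. The change from the first chart to the second is
\[
z'=z-\frac{q(z)^2}{w_1w_2},\qquad w'=\frac{q(z')}{q(z)}\,w .
\]
An element of $\Gamma$ with lower row $(a,b)$ acts in the first chart by $w_2\mapsto w_2-aq(z)^2/((az+b)w_1)$, followed by a transition function of $\nu$, and similarly in the second chart.

We thus have local holomorphic identifications of the ends of $Y$ and $Z$ whose transition maps are $\exp(\xi_{\alpha\beta})+O(r^{-4})$, for a cocycle $\xi_{\alpha\beta}$ of holomorphic vector fields of weight $-2$. Its $T_C$-component is $\pm q^2(w_1w_2)^{-1}\partial_z$ between charts with different $j$, and zero otherwise. Using a partition of unity on $E$, write $\xi_{\alpha\beta}=\xi_\alpha-\xi_\beta$ with smooth fields of weight $-2$. After correcting by the flows of the $\xi_\alpha$, the identifications agree up to $O(r^{-4})$, and we patch them. This gives (a), with $\mu=\pm\delbar\xi_\alpha$.

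For (b), extend the Euler field $\xi$ of $Y$ from the end to a smooth section of $T$ on $Z$. For the structure $J_Z$ we have $\delbar\xi=-\mathcal L_\xi\psi=2\mu+O(r^{-4})$, so we take $\eta=\frac12\delbar\xi$.

By Stokes' theorem, the left side of (c) is $\pm\lim_{\eps\to0}\int_{r=\eps}\mu\wedge\omega$. Up to $O(r^3)$, the form $\omega$ is the pull-back of the $K_Y$-valued $(1,1)$-form that it induces on $C$. Therefore only the $T_C$-component of $\mu$, restricted to the fibres $\C^2\setminus0$, contributes. It represents the \v Cech class $\pm q^2/(w_1w_2)$, whose residue gives the formula.
\end{proof}

\begin{rem}\label{rem:topology}
Blowing up $D\times\PP^1$ in the divisor at infinity of $\PP(\kappa\oplus\kappa\oplus\cO)$ gives the same threefold as blowing up the points $D$ on the zero section of $\PP(\nu\oplus\cO)$. So replacing a tube around $C$ by $Z$ amounts, smoothly, to blowing up $D$ and replacing a tube around the proper transform of $C$ by the $SU(2)$-bundle $\Gamma\backslash\SL\to\Gamma\backslash\HH^3$. The second operation is a handlebody surgery.
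\end{rem}

\subsection{Gluing}\label{sec:gluing}
Suppose that for every small $\lambda>0$ we are given a closed almost complex $6$-manifold $(X,J)$ and finitely many curves $C_i\subset X$ with disjoint tubular neighbourhoods, on which $J$ is integrable. The number of curves may depend on $\lambda$. Each $C_i$ carries a filling datum, taken from finitely many fixed compact families. Its punctured neighbourhood is identified with $\{0<r<1\}\subset Y_i$, and there $J$ has Beltrami form $\theta_i=O(r)$. We assume that $X^\circ=X\setminus\bigcup C_i$, with a metric which is cylindrical on these ends, has bounded geometry, and that $J$ has bounded derivatives. All bounds are to be uniform in $i$ and $\lambda$.

Let $\varrho$ equal $r$ on the ends and $1$ elsewhere. We write $\|\cdot\|$ for the norms of the spaces
\[
\cE^q=\varrho^{-7/4}C^{3-q,1/2}.
\]
Fix a cut-off function $\chi(r)$ which is $1$ for $r\leq\frac12$ and $0$ for $r\geq\frac34$, and put $\sigma_i=\delbar_J(\chi\mu_i)$ on $X^\circ$. Since $\mu_i$ is closed on $Y_i\setminus C_i$, we have $\sigma_i=O(r^{-1})$.

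\begin{prop}\label{prop:gluing}
Assume the following as $\lambda\to0$.
\begin{enumerate}[(G1)]
\item $\|N_J\|\leq c\lambda^3$.
\item The sequence $\cE^1\oplus\ell^\infty\to\cE^2\to\cE^3$ given by $(x,(c_i))\mapsto\delbar x+\sum c_i\sigma_i$ and by $\delbar$ is $(c,o(1))$-exact.
\item There are $a_i\in\C$ with $\frac12\leq|a_i|\leq2$ and a form $x^0$, bounded in $\varrho^{-9/8}C^{2,1/2}$, such that $\|\delbar x^0+\sum a_i\sigma_i\|\leq c\lambda$.
\end{enumerate}
Then for small $\lambda$ the manifold $X_\lambda$, obtained by replacing a tube around each $C_i$ by the filling $Z_i$, has a complex structure with $H^2(X_\lambda,T)=0$. Outside the given neighbourhoods this structure differs from $J$ by $O(\lambda^{1/2})$ in $C^{2,1/2}$.
\end{prop}
\begin{proof}
\emph{An approximate solution.} Choose $t_i$ with $t_i^2=a_i\lambda^2$. Multiplication by $t_i$ identifies $\{r_0<r<|t_i|^{-1}\}\subset Z_i$ with the neck $\{r_0|t_i|<r<1\}\subset X^\circ$, and this defines $X_\lambda$. On the neck, $J_{Z_i}$ has Beltrami form $\psi_i=a_i\lambda^2\mu_i+O(\lambda^4r^{-4})$. Extend $\varrho$ by the constant $r_0|t_i|$ over the rest of $Z_i$, and define $\cE^q$ on $X_\lambda$ as before.

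Let $\beta$ be a cut-off function which is $0$ on the cores and for $r\leq2r_0|t_i|$, and $1$ for $r\geq3r_0|t_i|$ and outside the necks. Let $J_\lambda$ be the structure which equals $J_{Z_i}$ on the cores, has Beltrami form $\beta\theta_i+\chi\psi_i$ on the necks, and equals $J$ elsewhere. On the necks,
\begin{equation}\label{eq:compare}
J_\lambda-J=O(\lambda^2r^{-2}),\qquad J_\lambda-J_{Z_i}=O(r).
\end{equation}
Since $\theta_i$ and $\psi_i$ are integrable, the Nijenhuis tensor of $J_\lambda$ on the neck is
\[
N(\beta\theta_i)+N(\chi\psi_i)+[\beta\theta_i,\chi\psi_i]=\lambda^2a_i\beta\sigma_i+O(\lambda^4r^{-3}).
\]
From now on $J_\lambda$ is the background structure. For $\phi_0=\lambda^2\beta x^0$, equations \eqref{eq:MC} and \eqref{eq:compare} give
\[
N(\phi_0)=N_J+\lambda^2\beta\Big(\delbar_Jx^0+\sum a_i\sigma_i\Big)+O(\lambda^4\varrho^{-25/8}).
\]
As $\varrho\geq\lambda/c$, it follows that
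\begin{equation}\label{eq:error}
\|N(\phi_0)\|\leq c\lambda^{21/8}.
\end{equation}

\emph{The linear estimate.} We claim that for every $y\in\cE^2(X_\lambda)$ there is $x$ with
\begin{equation}\label{eq:linear}
\|x\|\leq c\lambda^{-1/4}\|y\|,\qquad\|y-\delbar x\|\leq o(1)\|y\|+c\|\delbar y\|.
\end{equation}
Take the form $\eta$ of Lemma~\ref{lem:end} on $Z_i$, and put $\eta_i=t_i^{-2}\chi\eta$ on $X_\lambda$. Then $\eta_i=O(\varrho^{-2})$, so $\|\eta_i\|\leq c\lambda^{-1/4}$. By \eqref{eq:compare}, $\delbar\eta_i$ vanishes on the core and is $O(r^{-1})$ on the neck, and $\delbar\eta_i-\sigma_i=O(\lambda^2r^{-4})$. Choose cut-off functions on the necks, with derivatives $O(1/|\log\lambda|)$, as follows:
\begin{itemize}
\item $\beta_1$ rises from $0$ to $1$ on $\lambda^{4/5}\leq r\leq\lambda^{3/5}$;
\item $\beta_0$ rises from $0$ to $1$ on $\lambda^{3/5}\leq r\leq\lambda^{2/5}$;
\item $\beta_2$ falls from $1$ to $0$ on $\lambda^{2/5}\leq r\leq\lambda^{1/5}$.
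\end{itemize}
Treating $r\leq\lambda^{1/2}$ and $r\geq\lambda^{1/2}$ separately, we find $\|\delbar\eta_i-\beta_1\sigma_i\|\leq c\lambda^{3/8}$.

By \eqref{eq:compare}, $J_\lambda$ differs by $o(1)$ from $J$ on the support of $\beta_1$, and from $J_{Z_i}$ on that of $\beta_2$. Apply (G2) to $\beta_0y$ on $X^\circ$. Apply Lemma~\ref{lem:weighted} with $\delta=\frac74$ to $(1-\beta_0)y$ on each $Z_i$, which is possible by Proposition~\ref{prop:vanishing} since $|u|$ is comparable to $1/r$ there. We obtain
\[
\beta_0y=\delbar_Jx_1+\sum c_i\sigma_i+e_1,\qquad(1-\beta_0)y=\delbar_{J_Z}x_2+e_2,
\]
with $x_1$, $x_2$, $c_i$ bounded by $c\|y\|$, and $e_1$, $e_2$ bounded by $o(1)\|y\|+c\|\delbar y\|$. The $\eta_i$ have disjoint supports, so $x=\beta_1x_1+\beta_2x_2+\sum c_i\eta_i$ satisfies \eqref{eq:linear}.

\emph{Iteration.} Let $|\cdot|_*$ be the unweighted $C^{2,1/2}$ norm, so that $|x|_*\leq c\lambda^{-7/4}\|x\|$. Put $\phi_{n+1}=\phi_n-x_n$, where $x_n$ is given by \eqref{eq:linear} for $y=N(\phi_n)$. Suppose that $|\phi_n|_*$ and $|x_n|_*$ are at most $\lambda^{1/2}$. The second identity in \eqref{eq:MC} gives $\|\delbar N(\phi_n)\|\leq c\lambda^{1/2}\|N(\phi_n)\|$. The first then gives
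\[
\|N(\phi_{n+1})\|\leq\big(o(1)+c\lambda^{1/4}\big)\|N(\phi_n)\|\leq\tfrac12\|N(\phi_n)\|.
\]
By \eqref{eq:error}, $|\phi_0|_*+\sum|x_n|_*\leq c\lambda^{7/8}+c\lambda^{5/8}$, so the assumption holds at every step. The limit $\phi$ is of class $C^{2,1/2}$ and satisfies $N(\phi)=0$. It defines a complex structure by the Newlander--Nirenberg theorem in the form of \cite{NW}.

Estimate \eqref{eq:linear} persists for $\delbar_\phi$. Iterating it on a closed form $y$ shows that $y$ is exact, so $H^2(X_\lambda,T)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}
\subsubsection{The flat model}
Let $\zeta\colon C\to\PP^1$ be holomorphic of degree $d=20g$, and $L=\zeta^*\cO(1)$. The twistor space $\PP^1\times\R^4$ of Euclidean space is the total space of $\cO(1)\oplus\cO(1)$. Pulling back by $\zeta$, as in Blanchard's construction \cite{Bla}, identifies $Y$ with $C\times\R^4$, with complex structure $j\oplus I_\zeta$. Here $j$ is the structure of $C$ and $I_\zeta$ is the twistor family on $\R^4$. The slices $C\times\{\xi\}$ are holomorphic sections of $\nu$, and $|\xi|$ is a Hermitian norm. Put $Y(\rho)=C\times\{|\xi|<\rho\}$. Until further notice, norms are unweighted and refer to a product metric.

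The $(0,1)$-forms vanishing on the slices form a bundle $\cV$, spanned by the closed forms $\delbar\xi_1,\dots,\delbar\xi_4$. Along a slice it is the holomorphic quotient of a trivial bundle by $\nu^*$, and it is isomorphic to $L\oplus L$.

\begin{lem}\label{lem:G}
On $T$-valued $(0,3)$-forms on $Y$, the operator $\delbar$ has a bounded right inverse $G\colon C^{0,1/2}\to C^{1,1/2}$ which enlarges the projection of supports to $\R^4$ by an arbitrarily small amount.
\end{lem}
\begin{proof}
On sections of $\Lambda^2\cV\otimes T$, the operator $\delbar$ is the slicewise Cauchy--Riemann operator of $L^2\otimes(T_C\oplus\nu)$. This bundle has vanishing $H^1$, so there is a slicewise right inverse $G_0$. With $P$ and $S$ as in \eqref{eq:parametrix}, put $G=P+G_0S$.
\end{proof}

Fix a Schottky uniformization of $C$. Consider pairs $(w,q)$, where $w\in H^0(C,\nu)$ has its graph in $Y(\frac1{20})$, and $q\in H^0(C,L\otimes\kappa^{-1})$ has simple zeros. Let $\sigma_{w,q}$ be the translate by $w$ of the form $\delbar\chi\wedge\mu$ in Lemma~\ref{lem:end}, where for now $\chi$ is a fixed cut-off supported in $Y(\frac1{20})$. It is smooth, closed and supported in $Y(\frac1{10})$.

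\begin{lem}\label{lem:approx}
For every $\eps>0$ there are a constant $c$ and finitely many pairs $(w_i,q_i)$ with disjoint graphs and the following property. For every $T$-valued $(0,2)$-form $y$ supported in $Y(5)$, there are $x$ supported in $Y(9)$ and $c_i\in\C$, bounded by $c\|y\|$, with
\[
\Big\|y-\delbar x-\sum c_i\sigma_{w_i,q_i}\Big\|\leq\eps\|y\|+c\|\delbar y\|.
\]
\end{lem}
\begin{proof}
Let $\|y\|\leq1$. Replace $y$ first by $y-G\delbar y$ and then by $Sy=y-\delbar Py$. This reduces us to a precompact set of smooth closed forms supported in $Y(7)$. Choose a dense sequence of pairs $(w_i,q_i)$ with disjoint graphs, which is possible since $\nu$ is globally generated of rank two. By compactness, it suffices to show that the forms $\delbar x+\sum c_i\sigma_{w_i,q_i}$ are dense among smooth closed forms with compact support in $Y(9)$.

Let $\omega$ be a current on $Y(9)$ annihilating all these forms. It is a $\delbar$-closed $(0,1)$-current with values in $\Omega_Y^1\otimes K_Y$, and after adding an exact current we may assume it is smooth. By the Hahn--Banach theorem, it suffices to show that $\omega$ is exact.

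Put $L'=T_C\otimes L^2$. For $s\in H^0(L')$ and $w\in H^0(\nu)$ with graph in $Y(9)$, let
\[
\Phi(w,s)=\int_Cs\cdot w^*\omega .
\]
This is holomorphic in $w$, by Stokes' theorem. By Lemma~\ref{lem:end}(c), $\Phi(w_i,q_i^2)=0$ for all $i$. The squares $q^2$ span $H^0(L')$, since line bundles of degree at least $2g+1$ are normally generated \cite{Mum}. Hence $\Phi$ vanishes identically.

We claim that $\omega$ restricts to zero in $H^1(C,(\Omega^1_Y\otimes K_Y)|_C)$ on each slice. After a translation the slice is the zero section. Represent $\omega$ near it by a holomorphic \v Cech cocycle, and expand this in homogeneous components. The first two are classes
\[
\omega_0\in H^1(K_C\otimes L'^{-1}),\qquad\omega_1\in H^1(K_C\otimes L'^{-1}\otimes(J^1\nu)^*),
\]
where $J^1\nu$ is the bundle of $1$-jets. Together they determine the restriction in question, and
\[
\Phi(w,s)=\langle\omega_0,s\rangle+\langle\omega_1,s\otimes j^1w\rangle+O(|w|^2).
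\]
The sections $s\otimes j^1w$ span $H^0(L'\otimes J^1\nu)$. Indeed, this means that the multiplication map and the Gaussian map of $L'$ and $L$ are onto, which holds when both degrees are at least $2g+2$ and their sum is at least $6g+3$ \cite{Mum,BEL}. By Serre duality $\omega_0=\omega_1=0$, proving the claim.

On a slice, $\Omega^1_Y\otimes K_Y$ and $\cV\otimes\Omega^1_Y\otimes K_Y$ are sums of line bundles of negative degree, as $d>4g-4$. By the first fact the slicewise primitives of $\omega$ are unique, so they form a smooth section $v$. Then $\omega-\delbar v$ is a slicewise holomorphic section of $\cV\otimes\Omega^1_Y\otimes K_Y$. By the second fact it vanishes.
\end{proof}

\subsubsection{The adiabatic limit}
Let $p\colon X_0\to B$ be as in Theorem~\ref{thm:B}. Choose a fibrewise complex structure $j$ which is standard on $B\times D^2$, and let $z$ be the coordinate on $D^2$. On each fibre, consider the meromorphic functions whose only pole is at $z=0$, with leading term $z^{-d}$. By Riemann--Roch they form a bundle of affine spaces over $B$. A section of it is a smooth map $\zeta\colon X_0\to\PP^1$ which is holomorphic of degree $d$ on each fibre. So each $b\in B$ has a flat model $Y_b$. A connection and a framing of $B$ give the almost complex structure $J=j\oplus I_\zeta$ on $X_0$.

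Put $R=\lambda^{-3}$, and give $B$ the metric in which the framing is orthogonal of length $R$. Choose a maximal $1$-separated set $\mathcal N\subset B$. Over the ball of radius $10$ around $b\in\mathcal N$, normal coordinates and radial parallel transport identify $X_0$ with $Y_b(10)$, and $J$ differs from the model by $O(1/R)$. These balls have bounded overlap. Change $J$ by $O(1/R)$ so that it equals the model on each $Y_b(\frac14)$. Then $N_J=O(1/R)$, which gives (G1).

\emph{Exactness on $X_0$.} Let $\chi_b$, $b\in\mathcal N$, be a partition of unity with bounded derivatives, subordinate to the balls of radius $2$. With $G_b$ from Lemma~\ref{lem:G}, the operator $G_X=\sum G_b\chi_b$ satisfies $\delbar G_X=1+O(1/R)$. For a $(0,2)$-form $y$, put $y_b=\chi_by-G_X\delbar(\chi_by)$. Then $y_b$ is supported in $Y_b(5)$, and
\[
\|y_b\|\leq c\|y\|,\qquad\|\delbar y_b\|\leq cR^{-1}\|y\|,\qquad y=\sum y_b+G_X\delbar y .
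\]
Choose $\eps$ small compared with these constants and with the overlap.

Every fibre bounds a handlebody over which $f$ extends. For each point of $B$, apply Lemma~\ref{lem:approx} with such a handlebody. The finitely many data extend smoothly to a neighbourhood of the point, and on a smaller closed neighbourhood the lemma still holds for them, with $2\eps$. Finitely many such neighbourhoods, independent of $R$, cover $B$. Assigning one of them to each $b\in\mathcal N$, we get disjoint curves $C_i\subset X_0$ with filling data, and closed forms $\sigma_i$. Applying the lemma to each $y_b$ shows that the sequence in (G2), formed with unweighted norms on $X_0$, is $(c,\frac12)$-exact for large $R$. By Lemma~\ref{lem:iterate} it is $(c,O(1/R))$-exact.

\emph{Condition (G3).} Let $C_i'$ and $\sigma_i'$ be the translates of $C_i$ and $\sigma_i$ by a small vector $\xi\neq0$ in $\R^4$. The form $\sum(\sigma_i-\sigma_i')$ is closed and has norm $O(|\xi|)$. So it equals $\delbar x+\sum c_i\sigma_i+O(1/R)$, with $x$ and $c_i$ of size $O(|\xi|)$. Fix $\xi$, independently of $R$, so that $|c_i|\leq\frac12$ and all the curves are disjoint. Then
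\[
\delbar(-x)+\sum(1-c_i)\sigma_i-\sum\sigma_i'=O(1/R).
\]
Add the curves $C_i'$ to our list. Shrink the cut-off functions by a fixed factor so that their supports lie in disjoint tubes, and rescale $r$ so that these tubes have radius $1$. This changes each $\sigma_i$ by $\delbar$ of a bounded smooth form. We are now in the setting of Section~\ref{sec:gluing}, with $\theta_i=0$. A $T$-valued form which is bounded on $X_0$ is $O(\varrho^{-1})$ in the cylindrical metric. Hence (G3) holds.

\emph{Condition (G2).} Norms are now weighted. Let $y\in\cE^2(X_0^\circ)$. On the $i$-th tube, translated so that $C_i$ is the zero section, put $y_i=\chi y-G(\delbar\chi\wedge y)$. It has support in the tube, equals $y$ for $r\leq\frac14$, and $\delbar y_i=\chi\delbar y$. The threefold $\PP(\nu\oplus\cO)\supset Y$ is a $\PP^2$-bundle over a curve, so it has $H^2(T)=0$. By Lemma~\ref{lem:weighted}, $y_i=\delbar x_i+e_i$ with $\|x_i\|\leq c\|y\|$ and $\|e_i\|\leq c\|\delbar y\|$. The form
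\[
y'=y-\sum\big(\delbar(\chi x_i)+\chi e_i\big)
\]
vanishes for $r\leq\frac14$. Its unweighted norm on $X_0$ is therefore at most $c\|y\|$, and that of $\delbar y'$ is at most $c\|\delbar y\|$. Applying exactness on $X_0$ to $y'$ proves (G2).

Proposition~\ref{prop:gluing} now gives a compact complex threefold $X_1$ with $H^2(X_1,T)=0$. By Remark~\ref{rem:topology} it arises from $X_0$ by blow-ups of points and compatible handlebody surgeries, so it comes with a map $f_1\colon X_1\to M$.

\subsubsection{The fundamental group}
Call a smooth curve $C\subset X_1$ of genus $g$ \emph{good} if $f_1|_C$ is homotopic to the restriction of $f$ to a fibre, and its normal bundle $\nu_C$ has degree $2d$ and satisfies
\[
H^1(C,\nu_C\otimes F^{-1})=0\quad\text{for all line bundles }F\text{ with }\deg F\leq d-2g+1 .
\]
The slices of the flat model satisfy the last two conditions, which are open.

Let $B'\subset B$ be the complement of the balls of radius $\frac14$ around $\mathcal N$. Near each fibre over $B'$, the complex structure of $X_1$ is close to the model. Since $H^1(\nu(-x))=0$ for all $x\in C$, the implicit function theorem shows that for small $\lambda$ each point of $p^{-1}(B')$ lies on a good curve. By van Kampen's theorem, $p^{-1}(B')$ carries all of $\pi_1X_1$.

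The map $f_1$ is onto on $\pi_1$, and its kernel is normally generated by finitely many loops $\gamma$ in $p^{-1}(B')$. Deformations of a good curve which fix one of its points cover a neighbourhood of any other. Hence each $\gamma$ is homotopic to a loop running once around a cycle of good curves $C_1,\dots,C_k$, with $k\geq3$. Deformations fixing two points move the tangent lines there, and any third point, freely. So by general position we may assume that each cycle is a nodal curve with exactly $k$ nodes, and that different cycles are disjoint.

The normal bundle $\nu_0$ of such a cycle contains $\nu_{C_j}$ along $C_j$, with colength two. Let $L_0$ be a line bundle of degree $d-2g-2$ on each component. On each $C_j$, the bundles $\nu_0$ and $\nu_0\otimes L_0^{-1}$ have vanishing $H^1$ even after twisting down by the two nodes and one more point. Hence on the cycle both are globally generated with vanishing $H^1$. So the cycle deforms to a smooth curve $C'$ of genus $kg+1$. Its normal bundle $\nu'$ has degree $k(2d+2)$, and $\nu'\otimes L_0^{-1}$ is globally generated for a deformation of $L_0$.

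The arc of $\gamma$ in each $C_j$ is homotopic, relative to the nodes, to an embedded arc. This splits $C'$ as a connected sum of the $C_j$ and a torus which contains $\gamma$ and maps to $M$ through $\gamma$. Since $f_1(\gamma)$ is null-homotopic, $f_1|_{C'}$ extends over a handlebody $\cH'$ in which $\gamma$ bounds a disc.

Next we adjust the normal bundle. Two general sections give an inclusion $L_0\oplus L_0\subset\nu'$ which degenerates along a reduced divisor $\Delta$ of degree $k(4g+6)$. Blow up the points of $\Delta$. The normal bundle becomes $\nu'(-\Delta)$, and at each of these points the subsheaf $L_0(-\Delta)^{\oplus2}$ singles out a tangent direction of the exceptional plane. Blow up the line with this direction. The normal bundle of $C'$ is now $L_0(-\Delta)^{\oplus2}$, where
\[
\deg L_0(-\Delta)=k(d-6g-8)\geq3(kg+1).
\]
So $C'$ carries a filling datum with handlebody $\cH'$. The lines have normal bundle $\cO(1)\oplus\cO(-1)$. A blow-up whose centre has a normal bundle with vanishing $H^1$ preserves the condition $H^2(T)=0$.

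We apply Proposition~\ref{prop:gluing} to this fixed threefold and the curves $C'$. Local holomorphic identifications of a neighbourhood of $C'$ with its normal bundle agree up to $O(r)$, so patching them gives $\theta_i=O(r)$. Condition (G1) is trivial. Conditions (G2) and (G3), with $a_i=1$, follow from Lemma~\ref{lem:weighted} with $\delta=-\frac74$ and $\delta=-\frac98$. We obtain a threefold $X$ with $H^2(X,T)=0$.

The group $\pi_1X$ is a quotient of $\pi_1X_1$ in which all the loops $\gamma$ die. So $\pi_1X\to\pi_1M$ is an isomorphism. Finally, a general good curve is disjoint from the curves $C'$ and from $\Delta$. We choose the tubes around the $C'$ to avoid it, and then it persists in $X$ for small $\lambda$. This proves Theorem~\ref{thm:B}.\qed

\section{Existence}\label{sec:existence}

\subsection{Preliminaries}
Let $M$ be a closed connected almost complex $6$-manifold, $\pi=\pi_1M$ and $\Lambda=\Z[\pi]$. Let $P\to M$ be a fibration with fibre $K(A,2)$, where $A$ is a $\Lambda$-module. We write $MU_*$ for unitary bordism, $\PP^n$ for complex projective space, and $\KK$ for any finite power of $\PP^\infty$.

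A stable complex structure can be \emph{twisted} by a line bundle $\ell$, by adding $\ell-\bar\ell$. The corresponding map $\PP^\infty\to SO/U$ is $5$-connected. So two stable complex structures on a closed connected oriented $6$-manifold differ by a twist and by a change on a ball.

\begin{defin}
A class in $MU_6(P)$ is \emph{elementary} if it is represented by $\PP^3$ mapping to a fibre of $P$, or by a product $S\times\PP^2$, for a closed surface $S$, whose map to $M$ factors through $S$. All stable complex structures are allowed. Let $\cF$ be the subgroup generated by these classes. A class is \emph{admissible} if, modulo $\cF$, it is represented by a section $M\to P$, for some stable complex structure on $M$ inducing its orientation.
\end{defin}

\begin{lem}\label{lem:elementary}
\begin{enumerate}[(a)]
\item Let $\Sigma$ be a complex of dimension at most $2$, and let $\Sigma\times\KK\to P$ be a map whose projection to $M$ factors through $\Sigma$. Then $MU_6(\Sigma\times\KK)$ maps into $\cF$.
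\item Any map $M\times\KK\to P$ over $M$ sends classes of degree one over $M$ to admissible classes.
\end{enumerate}
\end{lem}
\begin{proof}
(a) As an $MU_*$-module, $MU_*(\KK)$ is generated by products of projective spaces. Since $(S^2\times S^2)\#\PP^2\cong2\PP^2\#\overline{\PP^2}$, the group $MU_4(\KK)$ is generated by classes with underlying manifold $\PP^2$. Modulo products, $MU_6$ is generated by a class with Milnor number $2$. Such a class is $[S^6]-[\PP^3]$, and $[S^6]=[\PP^3\#S^6]-[\PP^3]$. So $MU_6(\KK)$ maps into $\cF$. The group $MU_6(\Sigma\times\KK)$ is generated by $MU_6(\KK)$ and by products of surfaces in $\Sigma$ with classes in $MU_4(\KK)$.

(b) Filter $MU_6(M\times\KK)$ by the skeleta of $M$. The difference between a class of degree one and $[M]$ has its leading term in $H_4(M;MU_2(\KK))\cong H^2(M;\Z\oplus\pi_2\KK)$. Every such term is realized by twisting the structure of $M$ and choosing a map $M\to\KK$. What remains comes from the $2$-skeleton, so (a) applies.
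\end{proof}

\begin{lem}\label{lem:Kreck}
Let $X\to P$ be a map from a closed stably complex $6$-manifold which represents an admissible class, and suppose that $X\to P\times BU$ is $3$-connected. Then $X\#k(S^3\times S^3)$ is a stabilization of $M$ for some $k$.
\end{lem}
\begin{proof}
The space $\mathcal B=P\times BU$ has a model with finite $3$-skeleton. Start with the map $M\to\mathcal B$ given by admissibility. Adding an elementary class of the first kind is a connected sum with $\PP^3$, that is, a blow-up of a point.

For the second kind, suppose that $S\times\{*\}\to\mathcal B$ lifts up to homotopy to the manifold $M'$ constructed so far. We may take the lift to be an embedding, and the homotopy frames its normal bundle. The fibre sum of $M'$ and $S\times\PP^2$ along $S$ is $\mathcal B$-bordant to their disjoint union. It is a blow-up of $M'$ along $S$, and its map to $M$ factors up to homotopy through the blow-down.

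Blowing up points and a trivial $2$-sphere in this way, we first make $M'\to\mathcal B$ onto on $\pi_2$. After that all surfaces lift. We thus reach an iterated blow-up $M'$ of $M$ which is $\mathcal B$-bordant to $X$. Surgeries on finitely many $2$-spheres make $M'\to\mathcal B$ $3$-connected. These spheres are null-homotopic in $\mathcal B$, hence in $M$, so the result $M''$ is a stabilization.

By \cite[Theorem~2]{Kre}, closed $\mathcal B$-bordant $6$-manifolds with $3$-connected maps to $\mathcal B$ become diffeomorphic after connected sums with copies of $S^3\times S^3$. So $X\#k(S^3\times S^3)\cong M''\#l(S^3\times S^3)$. Each summand on the right is a conifold transition along a trivial sphere.
\end{proof}

\begin{lem}\label{lem:handle}
Let $S'$ be a surface with complex normal bundle in an oriented $6$-manifold $X$. If $S'$ contains a punctured torus whose inclusion in $X$ is null-homotopic, then $\Bl_{S'}X\cong\Bl_SX\#(S^3\times S^3)$ for a surface $S$ of genus one less.
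\end{lem}
\begin{proof}
Homotopic surfaces in a $6$-manifold are isotopic. So we may assume that $S'$ arises from a surface $S$ by adding a small trivial handle. Blow up $X\times[0,1]$ along the trace of this handle attachment. Near the critical point of the height function on the trace, the ambient manifold is $\R^3\times\C^2$, and the height is a quadratic form of index $1$ on $\R^3$ plus $\operatorname{Re}w_1$. On the blow-up of $\C^2$, the function $\operatorname{Re}w_1$ has exactly one critical point, of index $2$. Hence $\Bl_{S'}X$ arises from $\Bl_SX$ by one surgery on a $2$-sphere. This sphere lies in the blow-up of a ball along a disc, so it is homotopic to a multiple of the exceptional line. That line still has infinite order after the surgery. So the sphere is null-homotopic, and hence unknotted.
\end{proof}

\subsection{A surface bundle mapping to $M$}
In this section a \emph{family} over a space $B$ is a bundle of closed connected oriented surfaces $X\to B$, containing $B\times D^2$, together with a map $f\colon X\to M$ sending $B\times D^2$ to the base point. Its \emph{bordered part} is the complement of the open disc bundle. To \emph{enlarge} a family is to take the fibrewise connected sum with a constant one.

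\begin{prop}\label{prop:family}
There is a family $X_0\to B$ satisfying the hypotheses of Theorem~\ref{thm:B}, with $f$ of degree one and constant on a punctured torus in each fibre, which has the following property. For every fibration $P\to M$ with fibre $K(A,2)$, every lift $u\colon X_0\to P$ of $f$, and every stable complex structure on $X_0$ inducing its orientation, the class $[X_0,u]\in MU_6(P)$ is admissible.
\end{prop}

We begin with the universal family. Let $\theta$ be the tangential structure $BSO(2)\times M\to BO(2)$, with Thom spectrum $MT\theta=MTSO(2)\wedge M_+$. Let $\cM$ be the moduli space of connected $\theta$-surfaces with one standard boundary circle. It classifies families.

By \cite[Theorems~A and~B]{GRW}, $\cM$ is a homotopy commutative monoid, and the Pontryagin--Thom construction identifies its group completion with $\Omega^\infty MT\theta$. This holds for every connected tangential structure admitted by $S^2$. Let $\cM_\infty$ be a component of the telescope which inverts $\pi_0\cM$. By the group completion theorem in the form of \cite{RW}, the map $\cM_\infty\to\Omega^\infty_0MT\theta$ is acyclic.

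Let $\Omega'$ be the $2$-connected cover of $\Omega_0^\infty MT\theta$, and let $\cS\to\Omega'$ be the homotopy pull-back of $\cM_\infty$. This map is again acyclic. Over $\cS$, the union of the bordered parts of all stages is a bundle $\cU$ of surfaces of infinite genus. It comes with a map $f\colon\cU\to M$ and with the vertical Euler class $e\colon\cU\to\PP^\infty$. Recall that a group is \emph{superperfect} if its first and second homology vanish.

\begin{lem}\label{lem:universal}
\begin{enumerate}[(a)]
\item There is a closed stably framed $4$-manifold mapping to $\cS$ whose family has degree one over $M$.
\item Every map from a connected finite complex to $\cS$ factors through a connected finite complex with superperfect fundamental group.
\item The map $(f,e)\colon\cU\to M\times\PP^\infty$ has vanishing relative homology with coefficients in $\Lambda$ in degrees at most $3$.
\end{enumerate}
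\end{lem}
Part (c) is a form of the decoupling theorem of B\"odigheimer and Tillmann \cite{BT}.
\begin{proof}
(a) The spectrum $\mathbf E=\Sigma^2MTSO(2)$ has homotopy groups $\Z,0,\Z,0$ in degrees $0$ to $3$ \cite{MT}, and the natural map $\mathbf E\to MU$ is $3$-connected. So the image of the almost complex manifold $M$ in $MU_6(M,M^{(2)})$ lifts to $\mathbf E_6(M,M^{(2)})$. The boundary of this lift lies in $\widetilde{\mathbf E}_5(M^{(2)})=H_1(M;\pi_4\mathbf E)$ and dies in $\widetilde{\mathbf E}_5(M)$.

The map $H_1(\,\cdot\,;\pi_4\mathbf E)\to\widetilde{\mathbf E}_5(\,\cdot\,)$ is injective for the classifying space of a cyclic group. Indeed, in the Atiyah--Hirzebruch spectral sequence the only possible differentials into this term start from $H_4$ and $H_6$ with integer coefficients, which vanish. By naturality, applied to the cyclic summands of $H_1(M)$, it is injective for $M$. So the boundary vanishes, and there is a class of degree one in $\mathbf E_6(M)=\pi_4\Omega'$. The map $\cS\to\Omega'$ is an isomorphism on framed bordism. A preimage of $[S^4\to\Omega']$ is the required manifold, since the Pontryagin--Thom construction sends a family to the class of its total space.

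(b) Put $G=\pi_1\cM_\infty$. Then $\pi_1\cS$ is superperfect and is a central extension of $[G,G]$, so it is the universal one. We claim that each commutator $[a,b]$ in $G$ lies in a finitely generated perfect subgroup. Both $a$ and $b$ come from the fundamental group $H$ of one component of $\cM$. Gluing five such surfaces into a disc with five holes gives a homomorphism $H^5\rtimes\mathrm{Br}_5\to G$, which is the given map on the first factor. The commutator subgroup of the braid group $\mathrm{Br}_5$ is finitely generated and perfect \cite{GL}. So is the group generated by it and by its conjugates under $(a,1,1,1,1)$ and $(b,1,1,1,1)$. This group contains $(a,a^{-1},1,1,1)$ and $(b,1,b^{-1},1,1)$, whose commutator maps to $[a,b]$.

Hence $[G,G]$ is a filtered colimit of finitely presented perfect groups. Their universal central extensions are finitely presented and superperfect, with colimit $\pi_1\cS$. So a homomorphism from a finitely presented group to $\pi_1\cS$ factors through one of them. We realize this factorization by attaching finitely many cells of dimension $1$ and $2$.

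(c) Let $F$ be the homotopy fibre of $\cU\to M$. It suffices to show that $e\colon F\to\PP^\infty$ is an isomorphism on $H_i$ for $i\leq2$. Fix $m\geq5$ and let $\gamma$ be the universal bundle on $BSO(2)$. Define a tangential structure $\theta'$ by attaching the fibrewise one-point compactification of $\gamma\oplus\R^m$, along its section at infinity, to $BSO(2)\times\{*\}\subset BSO(2)\times M$. It retracts to $\theta$, and
\[
MT\theta'\simeq MT\theta\vee\Sigma^{\infty+m}\PP^\infty_+ .
\]
Let $\cM'$ be the corresponding monoid. The homotopy fibre of $\cM'\to\cM$ over a surface $\Sigma$ is the space of sections, trivial on $\partial\Sigma$, of a fibration with fibres $S^{T_x\Sigma}\wedge S^m\wedge(\Pi_x)_+$. Here $\Pi_x$ is the space of paths from $f(x)$ to the base point. By the scanning theorem \cite{McD,Bod}, this is equivalent to the space of configurations in $\Sigma$ with labels in $S^m\wedge(\Pi_x)_+$. In particular it is connected, and in degrees below $2m-1$ it has the homology of the subspace of one-point configurations.

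Let $\cS'$ be the pull-back of $\cM'_\infty$ to $\Omega'$. By the preceding description and by acyclicity for $\theta'$, we get for $i\leq2$
\[
H_i(F)\cong H_{m+i}(\cS',\cS)\cong H_{m+i}(\Omega'\times\Omega^\infty\Sigma^{\infty+m}\PP^\infty_+,\Omega')\cong H_i(\PP^\infty).
\]
The Pontryagin--Thom construction sends a one-point configuration to the tangent plane at that point, so this isomorphism is induced by $e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
\emph{Construction.} By Lemma~\ref{lem:universal}(a), (b) and framed surgery, there is a closed connected stably framed $4$-manifold $B_0\to\cS$ with superperfect fundamental group, whose family has degree one. Let $U_0$ be its bordered part, at a finite stage of the telescope.

The $\Lambda$-chain complex of the pair $(M\times\PP^\infty,U_0)$ is free and finitely generated in each degree. By Lemma~\ref{lem:universal}(c), its map to the complex of $(M\times\PP^\infty,\cU)$ is null-homotopic in degrees at most $3$, and the null-homotopy involves only finitely many simplices. So there are a finite complex $L$, through which $B_0\to\cS$ factors, and a finite stage $U_1\to L$ of $\cU$, such that the map of pairs induces zero on $H^3$ with any local coefficients $A$. Therefore
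\begin{equation}\label{eq:restriction}
\operatorname{im}\big(H^2(U_1;A)\to H^2(U_0;A)\big)\subset f^*H^2(M;A)+A^\pi\cdot e .
\end{equation}
By Lemma~\ref{lem:universal}(b) we may assume that $\pi_1L$ is superperfect.

Enlarging the family over $L$ preserves \eqref{eq:restriction} and the degree. We enlarge it so that the fibre is $\pi_1$-surjective, then by the mirror image of the fibre, and then by two tori with constant map. The map on the resulting fibre $C$ extends over a handlebody, because the double of a punctured surface bounds its product with an interval.

Framed surgeries on $0$-spheres and circles give a bordism $W\to L$ from $B_0$ to a manifold $B_1$, with $\pi_1B_1\cong\pi_1W\cong\pi_1L$. It is obtained from $B_1$ by attaching handles of index at least $3$. Let $B$ be the connected sum of $B_1$ with $\chi(B_1)/2$ copies of $S^1\times S^3$, over which we extend the family trivially. Then $B$ is stably parallelizable with Euler characteristic zero, hence parallelizable. Let $X_0\to B$ be the family.

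\emph{Reductions.} It suffices to treat the stable complex structure given by the vertical tangent bundle and the stable framing of the base. Indeed, a change on a ball adds an element of $\cF$, and twists are covered by applying the result to $P\times\PP^\infty$. Moreover, $B$ is bordant to $B_1$ by $4$-handles, and $u$ extends over the family on this bordism. So we may work with the family $p\colon X_1\to B_1$.

Since $f$ has degree one, it is injective on cohomology with local coefficients. As $f$ lifts to $P$, the $k$-invariant of $P\to M$ vanishes. After fixing a section, we identify sections with classes $s\in H^2(M;A)$, and lifts of $f$ with classes $u\in H^2(X_1;A)$. Let $\cG_s\subset MU_6(P)$ be generated by $\cF$ and by the images of all maps $M\times\KK\to P$ over $M$ which extend $s$. By Lemma~\ref{lem:elementary}(b), it suffices to show that $[X_1,u]\in\cG_s$ for some $s$.

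Consider a family over a closed stably complex $4$-manifold, and let $\tau$ be the Thom class of its disc bundle. Call a class $u$ on it \emph{$s$-tame} if
\[
u=f^*s+\sum a_jx_j+a\tau,\qquad a_j\in A^\pi,\quad a\in A,
\]
for integral classes $x_j$. The bordism class then lies in $\cG_s$. This is clear if $a=0$. The term $a\tau$ changes the map only on the disc bundle, so it changes the bordism class by one which factors through a map $\KK\to K(A,2)$, and such a class lies in $\cF$.

If the base $T$ is simply connected, the surface bundle is trivial, since the components of the group of diffeomorphisms of $C$ fixing $D^2$ are contractible. As $\pi_1C\to\pi$ is onto,
\begin{equation}\label{eq:Kunneth}
H^2(T\times C;A)=\big(H^2(T)\otimes A^\pi\big)+A\cdot\tau .
\end{equation}
So in this case every class is $s$-tame for every $s$.

\emph{Removing the part coming from the base.} Let $v\in H^2(B_1;A)$ be the restriction of $u$ to a constant section of $B_1\times\partial D^2$. Since $\pi_1B_1$ is superperfect, $H_2(B_1)$ is free and generated by spheres. By \eqref{eq:Kunneth} with $T=S^2$, the class $v$ takes values in $A^\pi$. Write $v=\sum a_jx_j$ with $a_j\in A^\pi$ and $x=(x_j)\colon B_1\to\KK$, and put $u'=u-p^*v$.

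The family $X_1\times\KK\to B_1\times\KK$ carries the class $u'+\sum a_j\iota_j$, where the $\iota_j$ are the generators of $H^2(\KK)$. Pulling it back defines a homomorphism
\[
MU_4(B_1\times\KK)\lra MU_6(P),
\]
which sends $[B_1,(\mathrm{id},x)]-[B_1,(\mathrm{id},*)]$ to $[X_1,u]-[X_1,u']$. The kernel of $MU_4(B_1\times\KK)\to MU_4(B_1)$ is generated by products of classes in $MU_2(B_1)$ and $MU_0(B_1)$ with reduced classes of $\KK$. All of these are combinations of simply connected manifolds. Hence $[X_1,u]-[X_1,u']\in\cG_s$ for every $s$.

\emph{Moving back to $B_0$.} The class $u'$ vanishes on the section. The family over $W$ is obtained from the union of $X_1$ and the section by attaching cells of dimension at least $4$. So $u'$ extends over it, still vanishing on the section, and $[X_1,u']=[X_0',u']$, where $X_0'$ is the enlarged family over $B_0$.

For the bordered part of a family, $H^2$ relative to the section is the first cohomology of the base with coefficients in a local system. It therefore depends only on the fundamental group of the base. Hence on the bordered part $u'$ is pulled back from $U_1$, and \eqref{eq:restriction} gives $u'|_{U_0}=f^*s+a_0e$ with $a_0\in A^\pi$.

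The complement of $U_0$ in $X_0'$ is a product with $B_0$, and $H^1(B_0;A)=0$ for constant coefficients. So $H^2(X_0',U_0;A)=A\cdot\tau$. Thus $u'$ is $s$-tame on $X_0'$, and $[X_1,u]\in\cG_s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
(a)$\Rightarrow$(b). Apply Theorem~\ref{thm:B} to the family of Proposition~\ref{prop:family}. We get a compact complex threefold $X$ and a map $X\to M$ of degree one which is an isomorphism on $\pi_1$. Such a map is onto on homology with coefficients in $\Lambda$, hence $2$-connected. So it has a Moore--Postnikov factorization $X\to P\to M$, in which $X\to P$ is $3$-connected and $P\to M$ has fibre $K(A,2)$.

Blowing up a point, and possibly a line in the exceptional plane, is a connected sum with a simply connected manifold $N_j$ with torsion-free homology. The traces of all the operations form a bordism over $M$ from $X_0\sqcup\bigsqcup N_j$ to $X$, where each $N_j$ maps to a point of $M$. Seen from $X$, it consists of $6$-handles and of copies of $\cH\times D^4$ attached along $\cH\times S^3$. So it has only cells of dimension $4$, $5$ and $6$ relative to $X$. Therefore the lift to $P$ and the stable complex structure of $X$ both extend over it.

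Each map $N_j\to K(A,2)$ factors through some $\KK$, so $[N_j]\in\cF$. By Proposition~\ref{prop:family}, the class $[X]\in MU_6(P)$ is admissible.

The curve in Theorem~\ref{thm:B}(2) has arbitrarily many disjoint small deformations $C_0,C_1,\dots$. Let $X'=\Bl_{C_0}X$. The difference $[X']-[X]$ comes from $MU_6(C_0)$, so $[X']$ is admissible by Lemma~\ref{lem:elementary}(a). Since $C_0$ is $\pi_1$-surjective,
\[
H_2(X';\Lambda)=H_2(X;\Lambda)\oplus\Z .
\]
The last summand is generated by an exceptional line, on which $c_1$ equals $1$. Moreover, $H_3(X';\Lambda)$ maps onto $H_3(X;\Lambda)$. Hence $X'\to P\times BU$ is $3$-connected. By Lemma~\ref{lem:Kreck}, some $X'\#k(S^3\times S^3)$ is a stabilization of $M$.

Now let $X''$ be the holomorphic blow-up of $X'$ along $C_1,\dots,C_k$. It is a compact complex threefold with $H^2(X'',T)=0$. Each $C_i$ contains a punctured torus which is trivial in $\pi_1X'=\pi$. By Lemma~\ref{lem:handle}, $X''$ is diffeomorphic to a blow-up of $X'\#k(S^3\times S^3)$ along $k$ surfaces. A surface can be moved off the $3$-spheres created by conifold transitions, so a blow-up of a stabilization is a stabilization. This proves (b) and the last assertion of the theorem.

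(b)$\Rightarrow$(c). The blow-down map to $M$ extends over the traces of the conifold transitions, since the spheres are null-homotopic in $M$. This gives a map $X\to M$ of degree one, after conjugating the complex structure if necessary. Neither operation changes the fundamental group, so Corollary~\ref{cor:A1} follows as well.

(c)$\Rightarrow$(a). Let $f\colon X\to M$ have degree one. For $y\in H^4(M;\Z/2)$, Wu's formula gives
\[
\langle y\cup f_!c_1(X),[M]\rangle=\langle\mathrm{Sq}^2f^*y,[X]\rangle=\langle\mathrm{Sq}^2y,[M]\rangle=\langle y\cup w_2(M),[M]\rangle .
\]
So $f_!c_1(X)$ is an integral lift of $w_2(M)$, and $M$ is almost complex by \cite[Theorem~9]{Wal}.\qed

\end{document}
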